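# Finite-dimensional and norm-continuous twistings of equivariant K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Atiyah and Segal realized every class in $H^3_G(X;\mathbb Z)$ by an infinite-dimensional equivariant projective bundle, on which $G$ in general acts only strongly continuously. For every compact Lie group $G$ we determine exactly which classes have finite-dimensional representatives, and exactly which have norm-continuous ones. The first result proves the conjecture of Tu, Xu and Laurent-Gengoux on twisted vector bundles for compact Lie group actions. We also show that the conjecture fails for general proper Lie groupoids. The main tool extends Pardon's theorem on enough vector bundles to positive-dimensional isotropy groups.

## 1. Results

Throughout, $G$ is a compact Lie group, $\mathbb T$ is the circle group, and cohomology is Čech cohomology.

The main theorem of Atiyah and Segal [AS, Prop. 6.3(iv)] says that the invariant $P\mapsto\eta_P$ identifies the group of stable, equivariantly locally trivial $G$-projective bundles on $X$ with $H^3_G(X;\mathbb Z)$. These bundles are infinite-dimensional. Their transition functions can be taken norm-continuous, but the action of $G$ cannot, once some isotropy group is infinite. We determine when each of these two defects can be removed.

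**Theorem A.** *Let $X$ be a compact metrizable $G$-space, or a finite-dimensional $G$-CW complex with finitely many orbit types. A class $\eta\in H^3_G(X;\mathbb Z)$ is the class of a $G$-projective bundle with finite-dimensional fibre if and only if it is torsion. If $n\eta=0$, the fibre can be taken to be $\mathbb P(\mathbb C^{n^k})$ for some $k$. In the CW case, $k$ depends only on $G$, $n$, $\dim X$ and the set of orbit types.*

Thus the Atiyah–Segal isomorphism restricts to an isomorphism
$$\mathrm{Br}_G(X)\cong \operatorname{Tors}H^3_G(X;\mathbb Z),$$
where $\mathrm{Br}_G(X)$ consists of finite-dimensional $G$-projective bundles modulo projectivized $G$-vector bundles.

For a homomorphism $\xi:\mathbb T\to G$, let $X^\xi$ be the fixed set of its image. Let $\eta_\xi\in H^1(X^\xi;\mathbb Z)$ be the second component of the restriction of $\eta$ to
$$H^3_{\mathbb T}(X^\xi;\mathbb Z)=H^3(X^\xi;\mathbb Z)\oplus H^1(X^\xi;\mathbb Z).$$

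**Theorem B.** *Let $X$ be a compact metrizable $G$-space with finitely many orbit types, and give $PU(\mathcal H)$ the norm topology. A class $\eta\in H^3_G(X;\mathbb Z)$ is the class of a principal $PU(\mathcal H)$-bundle with a continuous $G$-action if and only if $\eta_\xi=0$ for every $\xi:\mathbb T\to G$.*

Theorem A follows from a result on stacks, whose terms are defined in §2. It applies in particular to every proper Lie groupoid with compact orbit space.

**Theorem C.** *Let $\mathcal X$ be a Lie orbispace of finite type. Suppose it has a vector bundle on which every isotropy group acts with finite kernel. Then:*

1. *$\mathcal X$ has a vector bundle on which every isotropy group acts faithfully. Hence $\mathcal X$ is the quotient of a compact space by a unitary group.*
2. *Every $\mathbb T$-gerbe on $\mathcal X$ whose class is killed by $n$ has a twisted vector bundle of rank $n^k$ for some $k$.*

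### Previous results

The classification of stable bundles has been extended to groupoids, proper actions and other structure groups [TXL, BEJU, LU, SS]. Theorems A and B concern bundles which in general cannot be stable.

For trivial $G$, the realization of torsion classes is Serre's theorem [AS, Prop. 2.1(v)]. Tu, Xu and Laurent-Gengoux conjectured that every torsion twist on a proper Lie groupoid with compact orbit space admits a twisted vector bundle [TXL, Conj. 5.7]. See [D, FG] for special cases.

The strongest earlier result I know is Pardon's theorem [P]. For compact orbispaces with **finite** isotropy groups, it gives a vector bundle whose fibres are multiples of the regular representations. Applied to $\mu_n$-gerbes, it proves the conjecture when isotropy is finite. Ranks in that setting are studied in [R].

Theorems A and C allow positive-dimensional isotropy groups. Taking the zero bundle in Theorem C gives the finite-isotropy case. In §8 we show that the conjecture is false without some extra hypothesis. In Theorem B the new content is sufficiency; for finite isotropy its condition is vacuous.

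For a compact $G$-manifold and a torsion class $\eta$, the group $K^0_{G,\eta}(X)$ is the Grothendieck group of finite-rank twisted equivariant vector bundles, *provided one such bundle of positive rank exists* [TXL, Thm. 5.28, Cor. 5.31]. Theorem A removes this proviso.

The proof has two main ingredients. Section 3 constructs vector bundles by lifting an idempotent, and this settles the case of tori. Section 4 passes from tori to unitary groups by Berezin–Toeplitz quantization (cf. [BMS]). The link between Brauer classes and faithful bundles on $\mu_n$-gerbes comes from [EHKV], and the exterior-power argument controlling the rank follows [AW].

## 2. Preliminaries

A *Lie orbispace* will mean a topological stack $\mathcal X$ with compact metrizable coarse space $|\mathcal X|$ in which every point $x$ has a closed neighbourhood of the form $[S/H_x]$, called a *chart at $x$*. Here $H_x$ is a compact Lie group, $S$ is a compact metrizable $H_x$-space, and $x$ is represented by a fixed point. We identify closed subsets of $|\mathcal X|$ with closed substacks.

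We say $\mathcal X$ has *finite type* if each $S$ can be taken inside a finite-dimensional real representation of $H_x$. Then each chart has finitely many orbit types. Also $|\mathcal X|$ is finite-dimensional, since invariant polynomials embed $S/H_x$ in a Euclidean space.

By the slice theorem, $[X/G]$ is a Lie orbispace for compact metrizable $X$, and it has finite type if $X$ lies in a representation. Proper Lie groupoids with compact orbit space have finite type by the linearization theorem [CS].

A *bundle* means a bundle of separable Hilbert spaces whose transition functions and group actions are norm-continuous. A *vector bundle* is a bundle of finite rank. A norm-continuous representation $U$ of a compact group has a finite set $\operatorname{supp}U$ of isomorphism classes of irreducible constituents. We use three standard facts.

**(B1)** A homomorphism of bundles over a closed substack extends to $\mathcal X$. Indeed, on a chart one extends by the Tietze–Dugundji theorem and averages, and then one patches by a partition of unity. Consequently isomorphisms extend to neighbourhoods. So do isometric embeddings, by polar decomposition. In particular $E\cong S\times E_x$ on a small chart at $x$.

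**(B2)** Bundles can be glued along closed substacks, and bundles on $\mathcal X\times I$ are pulled back from $\mathcal X$, where $I=[0,1]$. Both statements follow from (B1) as in [At, §1.4].

**(B3)** If $\operatorname{supp}E_x\subset\operatorname{supp}F_x$ for all $x$, then $E$ embeds isometrically in $F^\infty=F\otimes\ell^2$. If $E$ has finite rank, it embeds in some $F\otimes\mathbb C^m$. Such embeddings exist at each point, hence locally by (B1), hence globally by a partition of unity. If the supports are equal everywhere, the Eilenberg swindle gives $E^\infty\cong E^\infty\oplus F^\infty\cong F^\infty$.

For $A=\mathbb T$ or $\mu_n$, the group $H^2(\mathcal X;A)$ classifies $A$-gerbes over $\mathcal X$ [Gi]. Over $BH_x$ a gerbe is given by a central extension $\widetilde H_x$. By continuity of cohomology, it equals $[S/\widetilde H_x]$ over a small chart. So a gerbe is a Lie orbispace, of finite type if $\mathcal X$ is.

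A *twisted bundle* is a bundle on the gerbe on which $A$ acts with weight one, that is, by scalar multiplication. A $\mathbb T$-gerbe whose class is killed by $n$ is induced from a $\mu_n$-gerbe, and the two have the same twisted bundles.

Finally, $H^2([X/G];\mathbb T)\cong H^3_G(X;\mathbb Z)$ [AS, Lemma 6.5], and $\eta_P$ is the class of the gerbe of local lifts of $P$ to a Hilbert bundle. That gerbe carries a tautological twisted bundle. Conversely, the projectivization of a nowhere zero twisted bundle descends to a projective bundle with the given gerbe of lifts. So Theorems A and B ask for nowhere zero twisted bundles, of finite and of arbitrary rank respectively.

## 3. Lifting idempotents

**Proposition 3.1.** *Let $\mathcal X$ have finite type, and let $V=V'\otimes\mathbb C^2$ be a vector bundle on it. Suppose given finite-dimensional representations $W_x$ of the groups $H_x$ such that:*

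*(i) for $y$ in a small chart at $x$, $W_y$ is isomorphic to the restriction of $W_x$ to $H_y$;*

*(ii) $W_x\otimes W_x\cong W_x\otimes V_x$.*

*Then for some $k\ge1$ there is a vector bundle $E$ with $E_x\cong W_x\otimes V_x^{\otimes(k-1)}$ for all $x$.*

**Proof.** Write $V^k=V^{\otimes k}$ and $W_k=W\otimes V^{k-1}$. Let $A$ be a compact polyhedron. A *structure of level $k$* on a closed substack of $\mathcal X\times A$ is a vector bundle $E$, with fibre at $(x,a)$ isomorphic to $(W_k)_x$, together with a linear isomorphism
$$\theta:E\otimes E\longrightarrow E\otimes V^k .$$
Its *stabilization* is the structure of level $k+1$ given by $E\otimes V$ and $\theta\otimes1_{V\otimes V}$, with the factors reordered. Structures can be glued along closed substacks. Extensions of structures are understood up to isomorphism.

Call a closed set $Z\subset|\mathcal X|$ *soft* if, for every compact polyhedral pair $(A,B)$, every structure on $Z\times B$ extends to $Z\times A$ after finitely many stabilizations. We show that every closed set is soft. The case $Z=|\mathcal X|$, $(A,B)=(\mathrm{pt},\emptyset)$ proves the proposition.

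*Step 1: homotopy extension.* Let $\mathcal Y'\subset\mathcal Y$ be closed, and let $\tau$ be a structure on $\mathcal Y'\times I$. We claim that if $\tau_0$ extends to a structure $(E,\theta)$ on $\mathcal Y$, then $\tau_1$ also extends to $\mathcal Y$.

By (B2), $\tau$ is given by a path of isomorphisms on the fixed bundle $E|_{\mathcal Y'}$, starting at $\theta$. By (B1), this path and $\theta$ extend to an isomorphism $\Theta$ on a neighbourhood of $\mathcal Y\times0\cup\mathcal Y'\times I$. Choose a continuous $u:|\mathcal Y|\to I$ which equals $1$ on $\mathcal Y'$ and has graph in that neighbourhood. Then $(E,\Theta(y,u(y)))$ extends $\tau_1$.

*Step 2: points are soft.* Fix $x$ and put $H=H_x$. Let $v,w_k\in R(H)$ be the classes of $V,W_k$ at $x$. By (ii),
$$W_a\otimes W_b\cong W_{a+b}\cong W_a\otimes V^b.$$
Therefore
$$\varepsilon:=2w_k-v^k\qquad\text{satisfies}\qquad \varepsilon^2=v^{2k}. \tag{1}$$

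For a representation $U$ with multiplicities $m_\rho$, the group $\operatorname{Aut}_H(U)=\prod_{\rho\in\operatorname{supp}U}GL_{m_\rho}(\mathbb C)$ is connected. For $i\geq1$, a map $g:S^i\to\operatorname{Aut}_H(U)$ has a class
$$c(g)=\sum_\rho\rho\otimes[g_\rho]\in R(H)\otimes\pi_i(GL_\infty(\mathbb C)).$$
We use the same notation for a family of isomorphisms between two representations, after composing with any fixed isomorphism. We have
$$c(gg')=c(g)+c(g'),\qquad c(g\otimes1_{U'})=[U']\,c(g).$$
If $m_\rho>i/2$ for all $\rho\in\operatorname{supp}U$, then $c$ is a bijection from homotopy classes onto the elements supported on $\operatorname{supp}U$. This holds for $U=W_{k+l}$ when $l$ is large, because its multiplicities are divisible by $2^{k+l-1}$.

By induction over simplices, it suffices to extend a structure $(E,\theta)$ of level $k$ from $\{x\}\times S^{j-1}$ to $\{x\}\times D^j$ after stabilization. For $j=0$ this follows from (ii). For $j=1$ it follows from connectedness of the automorphism groups. Let $j\ge2$.

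First we trivialize $E$. For $j=2$ it is already trivial. For $j\ge 3$, let $g$ be its clutching function. Since $E\otimes E\cong E\otimes V^k$, we have $2w_kc(g)=v^kc(g)$, that is, $\varepsilon c(g)=0$. By (1), $v^{2k}c(g)=0$. Hence $E\otimes V^l$ is trivial for large $l$. Renaming the level, we may assume $E=S^{j-1}\times W_k$.

Now $\theta$ has a class $c(\theta)$ supported on $\operatorname{supp}W_{2k}$. Stabilize $l$ times, with $l\geq2k$ large. This gives $\theta'$ with $c(\theta')=v^{2l}c(\theta)$. The element $\varepsilon v^{l-2k}c(\theta)$ is supported on $\operatorname{supp}W_{k+l}$, so it equals $c(h)$ for some $h:S^{j-1}\to\operatorname{Aut}_H(W_{k+l})$.

Changing the trivialization by $h$ replaces $\theta'$ by $\theta''=(h\otimes1)\theta'(h\otimes h)^{-1}$. By (1),
$$c(\theta'')=v^{2l}c(\theta)+(v^{k+l}-2w_{k+l})c(h)=v^{2l}c(\theta)-v^{l}\varepsilon\, c(h)=0 .$$
So $\theta''$ extends over the disc.

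*Step 3: local extension.* Let $\sigma$ be a structure on $Z\times B$, and let $x\in Z$. We claim that, after stabilization, $\sigma|_{N\times B}$ extends to $N\times A$ for some closed neighbourhood $N$ of $x$ in $Z$.

By Step 2, after stabilization there is an extension over $\{x\}\times A$. By (i) and (B1), its pullback along the retraction $N\to BH_x$ of a small chart is a structure $\sigma'$ on $N\times A$. The structures $\sigma'$ and $\sigma$ agree on $\{x\}\times B$. After shrinking $N$, (B1) identifies their bundles over $N\times B$, and the linear path between their isomorphisms consists of isomorphisms. Step 1 proves the claim.

*Step 4: gluing.* Let $\sigma$ be a structure on $(Z_1\cup Z_2)\times B$ whose restrictions have extensions $\sigma_i$ on $Z_i\times A$. Suppose $C=Z_1\cap Z_2$ is soft. We claim that $\sigma$ extends after stabilization.

The structures $\sigma_1$, $\sigma_2$ and $\sigma\times I$ define a structure on $C\times(A\times\partial I\cup B\times I)$. After stabilizing everything, extend it to $C\times A\times I$. Glue the result to $\sigma\times I$ on $Z_1\times B\times I$. This gives a structure $\tau$ on $(C\times A\cup Z_1\times B)\times I$ such that $\tau_0$ is the restriction of $\sigma_1$.

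By Step 1, $\tau_1$ extends to $Z_1\times A$. This extension agrees with $\sigma$ on $Z_1\times B$ and with $\sigma_2$ on $C\times A$, compatibly on $C\times B$. Gluing it to $\sigma_2$ proves the claim.

*Step 5: induction on $\dim Z$.* The empty set is soft. Let $\sigma$ be a structure on $Z\times B$. Covering dimension and inductive dimension agree for compact metric spaces. So $Z$ has a finite open cover $O_1,\dots,O_m$ such that $\dim\partial O_i<\dim Z$ and each $\overline{O_i}$ lies in a neighbourhood from Step 3.

Put $Z_i=\overline{O_i}\setminus\bigcup_{j<i}O_j$. These closed sets cover $Z$, and
$$Z_i\cap\bigcup_{j<i}Z_j\subset\bigcup_{j<i}\partial O_j.$$
The left side therefore has smaller dimension than $Z$, so it is soft. Repeated use of Step 4 extends $\sigma$. ∎

## 4. Descent from a flag bundle

**Proposition 4.1.** *Let $V$ be a vector bundle of rank $r\ge1$ on a Lie orbispace $\mathcal X$, and let $K_x$ be the kernel of the action of $H_x$ on $V_x$. Let $\pi:\mathcal F\to\mathcal X$ be the bundle of complete flags in $V$, and let $E$ be a bundle on $\mathcal F$. Then there is a bundle $E'$ on $\mathcal X$, of finite rank if $E$ is, with the following property: for every flag $\ell$ in $V_x$, each irreducible representation of $K_x$ occurring in $E_\ell$ occurs in $E'_x$.*

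**Proof.** *Toeplitz operators.* Let $\mathrm{Fl}=U(r)/\mathbb T^r$, with an invariant metric and the invariant probability measure. Put $\nu=r(r-1)/2$. Let $R_k$ be the irreducible representation of $U(r)$ with highest weight $k(r-1,\dots,1,0)$. By Weyl's formula its dimension is $d_k=(k+1)^\nu$.

A flag $\ell$ determines a highest weight line in $R_k$. Let $e_k(\ell)$ be the projection onto it. Schur's lemma gives $d_k\int e_k=1$. Put $\gamma(\ell,\ell')=\|e_1(\ell)e_1(\ell')\|$. Then $\gamma<1$ off the diagonal, because the highest weight is regular. The highest weight vector of $R_k$ is the $k$-th tensor power of that of $R_1$, so
$$\|e_k(\ell)e_k(\ell')\|=\gamma(\ell,\ell')^k,\qquad \int\gamma(\ell,\ell')^{2k}\,d\ell'=1/d_k .$$

Let $p(\ell)$ be a norm-continuous family of projections in a Hilbert space $U$. Define an operator on $R_k\otimes U$ by
$$\mathcal T_k(p)=d_k\int e_k(\ell)\otimes p(\ell)\,d\ell .$$
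Then $0\le\mathcal T_k(p)\le1$. We claim that
$$\|\mathcal T_k(p)^2-\mathcal T_k(p)\|\to0\qquad(k\to\infty,\ k\text{ even}), \tag{2}$$
uniformly over equicontinuous sets of families $p$.

Indeed $\mathcal T_k(p)=J^*pJ$, where $J:R_k\otimes U\to L^2(\mathrm{Fl};R_k\otimes U)$ is the isometry $(Jz)(\ell)=\sqrt{d_k}\,e_k(\ell)z$. With $\Pi=JJ^*$ we have
$$\mathcal T_k(p)-\mathcal T_k(p)^2=J^*p(1-\Pi)[p,\Pi]J.$$
The integral kernel of $\Pi$ is $d_ke_k(\ell)e_k(\ell')$. The Schur test gives
$$\|[p,\Pi]\|\le\sup_\ell\ d_k\int\|p(\ell)-p(\ell')\|\,\gamma(\ell,\ell')^k\,d\ell' .$$
For even $k$, the total mass $d_k\int\gamma^k=d_k/d_{k/2}$ is at most $2^\nu$. The mass outside any fixed neighbourhood of the diagonal tends to zero exponentially. This proves (2).

*Construction of $E'$.* Choose finitely many charts $\mathcal X_i=[S_i/H_i]$ whose interiors cover $\mathcal X$ and on which $V$ comes from a representation. Over $\mathcal X_i$ we have $\mathcal F=[(S_i\times\mathrm{Fl})/H_i]$.

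By Frobenius reciprocity, (B1) and compactness, there is a finite-dimensional representation of $H_i$ whose restriction to each isotropy group on $S_i\times \mathrm{Fl}$ contains all the constituents of $E$ there. So (B3) gives isometric embeddings $j_i:E\to\pi^*U_i$ over $\mathcal X_i$. Here $U_i$ is a bundle on $\mathcal X_i$, of finite rank if $E$ is.

Choose real functions $f_i$ on $|\mathcal X|$, supported in the interiors of the $\mathcal X_i$, with $\sum f_i^2=1$. Near a point $x$, let $U$ be the sum of those $U_i$ with $x\in\operatorname{supp}f_i$. Then $j=(f_ij_i):E\to\pi^*U$ is an isometry. Put $p=jj^*$.

Since $\mathcal T_k$ is $U(r)$-equivariant, applying it fibrewise gives an endomorphism $a$ of $R_k(V)\otimes U$, where $R_k(V)$ is the bundle associated to $V$ and $R_k$. On overlaps, these local constructions differ only by zero blocks.

By compactness, the families $p$ on the fibres of $\pi$ form an equicontinuous set. Hence there is a constant $0<\delta<1/2$ such that, on every fibre and for every unit vector $u$,
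$$p(\ell_0)u=u\text{ for some }\ell_0\quad\Longrightarrow\quad\int\langle p(\ell)u,u\rangle\,d\ell\ge \delta. \tag{3}$$
By (2), we can choose $k$ so that the spectrum of $a$ lies everywhere in $[0,\delta)\cup(1-\delta,1]$. The spectral subspaces for $(1-\delta,1]$ form bundles locally, and they are unaffected by zero blocks. So they glue to a bundle $E'$ on $\mathcal X$, of finite rank if $E$ is.

The group $K_x$ acts trivially on $R_k(V_x)$ and on the flags in $V_x$. Suppose the irreducible representation $\rho$ of $K_x$ occurs in $E_{\ell_0}$. Choose a unit vector $u$ in the $\rho$-isotypic part of the image of $p(\ell_0)$. By (3), the compression of $a$ to $R_k(V_x)\otimes u$ has normalized trace at least $\delta$. So $a$ has norm at least $\delta$ on the $\rho$-isotypic part of $R_k(V_x)\otimes U_x$. Its spectrum there must therefore meet $(1-\delta,1]$. Thus $\rho$ occurs in $E'_x$. ∎

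## 5. Proof of Theorem C

**Lemma 5.1.** *Let $\mathcal X$ have finite type, and put $T=\mathbb T^r$. Let $L_1,\dots,L_r$ be line bundles such that each resulting homomorphism $\varphi_x:H_x\to T$ has finite kernel $K_x$. Then there is a vector bundle on which every $K_x$ acts faithfully.*

**Proof.** By (B1) and finite type, only finitely many subgroups $\varphi_x(H_x)$ and orders $|K_x|$, $|\pi_0H_x|$ occur. The identity components $H_x^0$ are tori.

*First suppose that each $\varphi_x$ is injective on $H_x^0$.* For each of the finitely many groups $A=\varphi_x(H_x)$, extend all characters of $A/A^0$ to $T$ and take their direct sum. Let $V_0$ be the tensor product of these representations. Its character vanishes on $A\setminus A^0$ for every such $A$.

Regard $V_0$ as a vector bundle by means of the $L_i$. Let $m$ be a common multiple of the numbers $|\pi_0H_x|$, and put
$$V=V_0\otimes\mathbb C^{2m},\qquad W_x=(V_0)_x\otimes\mathbb C[\pi_0H_x]^{\oplus 2m/|\pi_0H_x|}.$$
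The character of $W_x$ is $\chi_{V_x}\cdot 1_{H_x^0}$. This gives condition (ii) of Proposition 3.1.

For condition (i), let $H_y\subset H_x$ be an isotropy group in a small chart. We must show that $\chi_V(h)=0$ for $h\in(H_y\cap H_x^0)\setminus H_y^0$. Injectivity on $H_x^0$ gives $\varphi(h)\notin\varphi(H_y^0)=\varphi(H_y)^0$. So $\chi_V(h)=0$ by the choice of $V_0$.

Proposition 3.1 now gives a vector bundle with fibres $W_x\otimes V_x^{k-1}$. The group $K_x$ acts trivially on $V_0$ and injects into $\pi_0H_x$, so it acts faithfully on these fibres.

*In general*, let $N$ be a common multiple of the $|K_x|$. Let $\mathcal X'\to\mathcal X$ be the $\mu_N^r$-gerbe of $N$-th roots $M_i$ of the $L_i$. It has charts $[S/H_x']$, where
$$H_x'=\{(h,t)\in H_x\times T:\varphi_x(h)=t^N\}.$$
The $M_i$ give the homomorphism $\varphi'_x(h,t)=t$, with kernel $K_x\times1$.

The homomorphism $h\mapsto(h^N,\varphi_x(h))$ maps $H_x^0$ onto the identity component of $H_x'$, by comparison of dimensions. Since $\varphi_x(h)=1$ implies $h^N=1$, the map $\varphi_x'$ is injective on that component.

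The first case therefore gives a vector bundle $E$ on $\mathcal X'$ on which each $K_x$ acts faithfully. Decompose $E=\bigoplus E_a$ under the central subgroup $\mu_N^r$, with $a\in\{0,\dots,N-1\}^r$. Then $\mu_N^r$ acts trivially on
$$\bigoplus_a E_a\otimes M_1^{-a_1}\otimes\cdots\otimes M_r^{-a_r},$$
so this bundle descends to $\mathcal X$. The actions of the $K_x$ are unchanged. ∎

**Proof of C(1).** Let $V$ be the given bundle, with finite kernels $K_x$. By adding trivial bundles we may assume it has constant positive rank. Its flag bundle $\mathcal F$ has finite type, because $\mathrm{Fl}$ embeds equivariantly in the space of hermitian matrices.

On $\mathcal F$ the bundle $V$ splits into line bundles, whose joint kernel at a flag over $x$ is $K_x$. Lemma 5.1 and Proposition 4.1 give a vector bundle $E'$ on $\mathcal X$ on which every $K_x$ acts faithfully. Then $V\oplus E'$ is faithful. After we make its rank constant, its unitary frame bundle is the required compact space. ∎

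**Proof of C(2).** We may assume $n\geq 2$. Lift the gerbe to a $\mu_n$-gerbe $\mathcal G$. The pullback of $V$ to $\mathcal G$ still has finite kernels. By C(1), $\mathcal G$ has a faithful vector bundle $F$.

Decompose $F=\bigoplus_{a\in\mathbb Z/n}F_a$ by weights. Partition $|\mathcal X|$ into finitely many open and closed sets on which all these summands have constant rank. On each set, the weights that occur generate $\mathbb Z/n$. So some nonzero tensor product of the $F_a$ has weight one. Taking multiples to equalize the ranks gives a twisted vector bundle $E$ of constant rank $m>0$.

Let $q$ be a prime not dividing $n$, and let $q^b$ be the largest power of $q$ dividing $m$. The bundle $\Lambda^{q^b}E$ has weight $q^b$ and rank $\binom m{q^b}$, which is prime to $q$. A suitable tensor power of it has weight one and rank prime to $q$.

Hence the greatest common divisor $e$ of the ranks of twisted vector bundles of constant rank divides a power of $n$. These ranks form an additive semigroup, which therefore contains all large multiples of $e$. In particular it contains $n^k$ for large $k$. ∎

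On a Lie groupoid the bundles obtained can be made smooth. Write such a bundle as the image of a block projection, using local embeddings and a partition of unity as in §4. Then approximate the blocks by smooth invariant ones and take a spectral projection.

## 6. Proof of Theorem A

A bundle $Q$ with fibre $\mathbb P(\mathbb C^m)$ has $m\eta_Q=0$, by [AS, Prop. 2.1(iv)] applied to the Borel construction. Conversely, let $n\eta=0$.

**The compact case.** By the Peter–Weyl theorem, $X$ embeds equivariantly in a countable product of finite-dimensional representations. So $X$ is the inverse limit of its images $X_i$ in the finite products. In degree 3 we may replace $EG$ by a highly connected compact Stiefel manifold. Continuity of Čech cohomology then shows that $\eta$ is pulled back from a class on some $X_i$ which is killed by $n$.

The stack $[X_i/G]$ has finite type, and a faithful representation of $G$ gives a faithful vector bundle on it. Apply Theorem C(2), projectivize, and pull back to $X$.

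**The CW case.** Let $d=\dim X$, and let $H_1,\dots,H_s$ represent the orbit types. Order them so that $H_i$ is not subconjugate to $H_j$ for $i<j$. The class $\eta$ is the Bockstein of a class in $H^2_G(X;\mathbb Z/n)$. The latter is represented by a $G$-map
$$X\to\mathcal K=\operatorname{Map}(EG,K(\mathbb Z/n,2)).$$
The groups $\pi_i(\mathcal K^H)=H^{2-i}(BH;\mathbb Z/n)$ are finite. So each $\mathcal K^H$ is weakly equivalent to a complex with finite skeleta.

We build a finite $G$-CW complex $Y$ and a $G$-map $Y\to\mathcal K$ which is $d$-connected on $H_j$-fixed points for every $j$. Start with the empty complex. Treat $H=H_1,\dots,H_s$ in turn, and for each treat $m=0,\dots,d$ in turn.

Suppose $Y^H\to\mathcal K^H$ is $(m-1)$-connected. Since $Y^H$ has the homotopy type of a finite complex, attaching finitely many ordinary $m$-cells makes the map $m$-connected [W]. Attach the corresponding cells $G/H\times D^m$ to $Y$. On $H$-fixed points this attaches copies of $(N_G(H)/H)\times D^m$. These consist of the chosen cells and further cells of dimension at least $m$, so the resulting map is $m$-connected. The fixed sets of the earlier subgroups are unchanged. This completes the construction.

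Now $X\to\mathcal K$ lifts to $Y$ up to $G$-homotopy, cell by cell. Apply the compact case to the Bockstein of the class on $Y$, and pull back. Since $Y\to\mathcal K$ depends only on $G$, $n$, $d$ and the $H_j$, so does $k$. ∎

This proves that $\mathrm{Br}_G(X)\to\operatorname{Tors}H^3_G(X;\mathbb Z)$ is surjective. Injectivity is formal. If $\eta_Q=\eta_{Q'}$, then $Q^*\otimes Q'=\mathbb P(E)$ for a $G$-vector bundle $E$, and $Q\otimes\mathbb P(E)\cong Q'\otimes\mathbb P(\operatorname{End}Q)$.

## 7. Proof of Theorem B

Let $\mathcal G$ be the $\mathbb T$-gerbe of $\eta$. Its isotropy groups are central extensions $\widetilde G_x$ of the groups $G_x$.

For $x\in X^\xi$, the weight-one characters of the pulled-back extension $\xi^*\widetilde G_x$ form a torsor under $\operatorname{Hom}(\mathbb T,\mathbb T)=\mathbb Z$. These torsors form a principal $\mathbb Z$-bundle $\Lambda_\xi\to X^\xi$. It is the bundle of isomorphism classes of trivializations of the gerbe along the fibres of $X^\xi\times B\mathbb T\to X^\xi$. Its class is therefore the component of $\eta$ in $H^1(X^\xi;H^2(B\mathbb T;\mathbb Z))$, up to sign. So $\eta_\xi=0$ if and only if $\Lambda_\xi$ has a section. Note that a $\mathbb Z$-torsor is totally ordered.

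**Necessity.** Let $E$ be a nowhere zero twisted bundle. By (B1), the largest weight of $\xi^*\widetilde G_x$ on $E_x$ is a continuous section of $\Lambda_\xi$.

For sufficiency we need a standard fact about sums of finite sets.

**Lemma 7.1.** *If nonempty finite subsets $A,A'$ of a lattice have the same convex hull, then $A+C=A'+C$ for some nonempty finite set $C$.*

**Proof.** Put $B=A\cup A'$, and write $mB$ for the $m$-fold sum $B+\dots+B$. Choose $N\geq1$ such that, for each $b\in B$, the vector $Nb$ is a sum of $N$ elements of $A$ and also a sum of $N$ elements of $A'$. If $m>N|B|$, every sum of $m$ elements of $B$ repeats some term $N$ times. Hence $mB=A+(m-1)B=A'+(m-1)B$. ∎

**Sufficiency when $G=T$ is a torus.** Choose sections $s_\xi$ of all the $\Lambda_\xi$. They are $T$-invariant, because $T$ is connected. We identify a finite set of characters of $T$ with their direct sum.

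The identity component $\widetilde T_x^0$ is central in $\widetilde T_x$, since the commutator pairing maps the connected group $T_x^0$ continuously to the discrete dual of $T_x$. So $\widetilde T^0_x$ acts on each irreducible representation of $\widetilde T_x$ by a single character.

Only finitely many Lie algebras $\mathfrak t_x\subset\mathfrak t$ occur, and they are rational subspaces. Choose a complete unimodular fan in $\mathfrak t$ in which each $\mathfrak t_x$ is a union of cones [F, §2.6]. Let $\Xi\subset\operatorname{Hom}(\mathbb T,T)$ be the finite set of primitive generators of its rays.

Cover $\mathcal G$ by finitely many charts $Z_i$ at points $x_i$. On $Z_i$ take the twisted vector bundle $U_i$ given by an irreducible weight-one representation of $\widetilde T_{x_i}$. For $y\in Z_i$, the group $\widetilde T_y^0$ acts on $U_i$ by a single character $\lambda_i(y)$. We take the charts so small that, for each $\xi\in\Xi\cap\mathfrak t_{x_i}$, the integer
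$$g_i(\xi)=s_\xi(y)-\xi^*\lambda_i(y)$$
is independent of the $\xi$-fixed point $y\in Z_i$. Put $g_i(\xi)=0$ for the other $\xi\in\Xi$, and extend $g_i$ linearly over each cone. Its linear pieces are integral, by unimodularity.

For a finite set $A$ of characters of $T$, let $h_A=\max_{a\in A}a$ be its support function on $\mathfrak t$. Choose integral linear forms $\alpha$ defining the hyperplanes spanned by the walls of the fan. A large integer multiple of $\sum|\alpha|$ has the form $h_B$ and makes every $g_i+h_B$ convex. So $g_i+h_B=h_{A_i}$ for nonempty finite sets $A_i$ of characters.

Let $y\in Z_i\cap Z_j$. Then
$$h_{A_i}-h_{A_j}=g_i-g_j=\lambda_j(y)-\lambda_i(y)\qquad\text{on }\mathfrak t_y .$$
Indeed this holds on $\Xi\cap\mathfrak t_y$, and $\mathfrak t_y$ is a union of cones. Hence the sets of characters of $\widetilde T_y^0$ on $U_i\otimes A_i$ and on $U_j\otimes A_j$ have the same convex hull. Characters of $T_y^0$ extend to $T$. By Lemma 7.1, the two sets therefore become equal after tensoring with a nonzero representation of $T$.

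Tensor further with a representation of $T$ which restricts to $\mathbb C[\pi_0T_y]$ on $T_y$. For any representation $M$ of $\widetilde T_y$ we have
$$M\otimes\mathbb C[\pi_0T_y]=\operatorname{Ind}_{\widetilde T_y^0}^{\widetilde T_y}\operatorname{Res}M .$$
So the two resulting representations of $\widetilde T_y$ have the same support.

Equality of supports persists near $y$, by (B1), and it persists under further tensor products. By compactness there is a single nonzero representation $D$ of $T$ such that the bundles $E_i=U_i\otimes A_i\otimes D$ have equal supports at all points of all overlaps.

Now glue inductively. Suppose $E$ is a twisted bundle on $Z_1\cup\dots\cup Z_{j-1}$ with these supports. By (B3), $E^\infty$ and $E_j^\infty$ are isomorphic on the intersection with $Z_j$. Glue them by (B2). In the end we obtain a nowhere zero twisted bundle on $\mathcal G$.

**Sufficiency when $G=U(r)$.** Let $V$ be the bundle on $\mathcal G$ given by the standard representation. Its kernels $K_x$ are the central circles. Its flag bundle is the gerbe of $\eta$ over $[X/T]$, where $T=\mathbb T^r$.

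The $T$-space $X$ has finitely many orbit types, since each compact manifold $G/H$ does. So the torus case gives a nowhere zero twisted bundle on the flag bundle. Apply Proposition 4.1 and take the weight-one part of $E'$. It is nowhere zero.

**Sufficiency in general.** Embed $G$ in $U=U(r)$ and put $Y=U\times_GX$. Then $[Y/U]=[X/G]$, and $Y$ has finitely many orbit types. It remains to check the hypothesis for $Y$.

For $\xi:\mathbb T\to U$, the set $(U/G)^\xi$ is a finite disjoint union of orbits of the centralizer $Z_U(\xi)$. After conjugating $\xi$, a given orbit passes through the identity coset. Then $\xi$ takes values in $G$, and the part of $Y^\xi$ over this orbit is $Z_U(\xi)\times_{Z_G(\xi)}X^\xi$. So it suffices to find a $Z_G(\xi)$-invariant section of $\Lambda_\xi$ over $X^\xi$.

Any section is fixed by the identity component of $Z_G(\xi)$, so it has finitely many translates. Their pointwise maximum is invariant.

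In every case we have a nowhere zero twisted bundle. Tensoring it with $\ell^2$ and projectivizing gives the required $PU(\mathcal H)$-bundle. ∎

## 8. The conjecture fails for general proper Lie groupoids

We adapt an untwisted example of Lück and Oliver [LO]. Let
$$M=\begin{pmatrix}1&2\\2&5\end{pmatrix},\qquad\widetilde\Gamma=\mathbb T^2\rtimes_M\mathbb Z,\qquad z=(-1,1)\in\mathbb T^2 .$$
The element $z$ is central, because $M$ is the identity modulo 2. The Lie group $\Gamma=\widetilde\Gamma/\langle z\rangle$ acts properly and cocompactly on $\mathbb R$ through translation by $\mathbb Z$. The double cover $\widetilde\Gamma\to\Gamma$ defines a twist on the groupoid $\Gamma\ltimes\mathbb R$ which is killed by 2.

A twisted vector bundle is a $\widetilde\Gamma$-vector bundle on $\mathbb R$ on which $z$ acts by $-1$. Its finite set of $\mathbb T^2$-weights is constant along $\mathbb R$, and hence invariant under $M$. The eigenvalues of $M$ are $3\pm2\sqrt2$, so its only finite orbit on the weight lattice is $\{0\}$. Thus $z$ also acts trivially, and the bundle is zero.

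So Conjecture 5.7 of [TXL] is false as stated. By Theorem C, it holds whenever the groupoid has a vector bundle on which the isotropy Lie algebras act faithfully.
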